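# Hypersurfaces of Four-Dimensional Space Forms with Constant Mean and Scalar Curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a hypersurface in a $4$-dimensional space of constant curvature, and suppose that its mean curvature and its scalar curvature are both constant. Must its principal curvatures be constant? We show that they must, with no assumption of compactness or completeness and for every value of the ambient curvature. For minimal hypersurfaces of $S^4$ this proves Bryant's conjecture, the local form of Chern's conjecture. The formal solutions of the structure equations form a compact set, on which a maximum principle holds. If there were a counterexample, an extremal formal solution would have an axis of symmetry along which the principal curvatures vary. We show that the equations along such an axis are incompatible.

## 1. Introduction

### 1.1. The problem

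Let $M^3$ be a connected hypersurface in a Riemannian $4$-manifold of constant curvature $c$, with first and second fundamental forms $g$ and $h$. Put $H=\frac13\operatorname{tr}h$ and $\phi=h-Hg$. The scalar curvature is $6(c+H^2)-|\phi|^2$. When this and $H$ are constant, the principal curvatures depend on the single function
$$f=\operatorname{tr}\phi^3 .$$
The problem is to decide whether $f$ is then constant, i.e., whether $M$ is isoparametric.

Bryant conjectured that it is for every piece of minimal hypersurface in $S^4$ (see [6, 12]). For *closed* hypersurfaces of $S^4$ the problem was solved by Chang [6, 7], after work of Peng and Terng [11] and of de Almeida and Brito [2]. Chang also obtained local results at points where two principal curvatures coincide. Cheng and Wan [9] treated *complete* hypersurfaces of $\mathbb R^4$. For complete minimal hypersurfaces of $\mathbb H^4$, Cheng and Peng [8] obtained an upper bound on $|h|^2$.

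I know of no earlier solution of the local problem, nor of the complete problem in $\mathbb H^4$, although this account may miss very recent work. None of the results just quoted is used below.

### 1.2. Initial discussion

For a graph, the problem consists of two second-order equations for one function. The global results rely on integration over $M$ or on a point where $f$ is nearly extremal. A small piece of hypersurface provides neither.

Bryant and Clelland [4] treat another overdetermined problem, that of finding a flat orthonormal coframing $\omega=\mathbf a^{-1}\mathrm d\mathbf x$ with $\mathrm d\omega$ prescribed. They consider all integral elements at once, use $\mathrm{SO}(3)$ normal forms to see how the tableau depends on the integral element, and choose one whose tableau is favourable. Our choice of an extremal integral element loosely resembles theirs, but we use it to prove rigidity. The main ingredient is compactness, whose effect can already be seen in their setting.

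**Example 1.1.** Let $\mathbf a$ be a smooth map from a ball about $0\in\mathbb R^n$ to $\mathrm{SO}(n)$, and suppose that $\Omega=\mathrm d(\mathbf a^{-1}\mathrm d\mathbf x)$ has constant coefficients. The Levi-Civita form $\mathbf a^{-1}\mathrm d\mathbf a$ is determined algebraically by $\mathbf a$ and $\Omega$. Hence $\partial_k\mathbf a=V_k(\mathbf a)$ for certain polynomial vector fields $V_k$ on $\mathrm{SO}(n)$.

By compactness, the time-one flow of $\sum x^kV_k$ extends $\mathbf a$ analytically to all of $\mathbb R^n$, and the equation persists. Stokes' theorem on large discs gives $\Omega=0$, so $\mathbf a$ is constant. For $n\le3$ this is a theorem of Acharya and Ginster [1].

For hypersurfaces we do not extend solutions. We work directly on the space of formal solutions.

### 1.3. A differential system

The case $\phi=0$ is trivial, so we rescale to make $|\phi|^2=2$. The constants $c,H\in\mathbb R$ are arbitrary but fixed. The system is
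$$
\begin{gathered}
R_{ijkl}=c(g_{ik}g_{jl}-g_{il}g_{jk})+h_{ik}h_{jl}-h_{il}h_{jk},\\
h_{ijk}=h_{ikj},\qquad \operatorname{tr}h=3H,\qquad |\phi|^2=2,
\end{gathered}\tag{1.1}
$$
where additional indices on $h$ denote covariant derivatives.

A *formal solution* is a pair $(g,h)$ of symmetric matrices over $\mathbb R[[X^1,X^2,X^3]]$ satisfying (1.1), with $g(0)>0$. These are the integral elements of the infinite prolongation of (1.1), and we write $Z$ for the set of them. An *invariant* is a polynomial in complete contractions of $h$ and its covariant derivatives. It assigns a power series to each formal solution, and the constant term of that series is a function on $Z$.

A *half-turn* is a rotation through $\pi$. We say that a formal solution *has an axis* if, in normal coordinates, it is invariant under a half-turn along whose fixed line $f$ is not constant. Section 2 shows that a non-isoparametric solution gives rise to a formal solution with an axis. Section 3 shows that there is none.

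### 1.4. Background

We use Simons' formula [13], the extension theorem for places, and Puiseux's theorem. From real algebraic geometry [3] we use the Tarski–Seidenberg theorem: images and closures of semialgebraic sets are semialgebraic, and first-order statements about them remain true over any real closed extension of $\mathbb R$.

## 2. Analysis of the differential system

### 2.1. Notation

Components refer to orthonormal frames. Write $T=\nabla h$, which is totally symmetric and trace-free. Simons' formula is
$$\Delta h=3c\,\phi+3Hh^2-|h|^2h. \tag{2.1}$$
Since $|h|^2$ is constant, it gives
$$|T|^2=\Sigma,\qquad \Sigma:=4-6(c+H^2)-3Hf. \tag{2.2}$$

Suppose that the principal curvatures $\lambda_i$ are distinct. Let $e_i$ be a principal frame, with dual coframing $\omega^i$ and connection forms $\nabla e_i=\sum_j\omega_{ij}e_j$. Set
$$\mu_1=\lambda_2-\lambda_3,\qquad K_{12}=c+\lambda_1\lambda_2,\qquad t=h_{123}.$$
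These formulas, and those in the rest of this subsection, stand also for their cyclic permutations. Note that $\sum\mu_i^2=6$.

The vector $(\lambda_i)$ lies on a fixed circle. Hence $\mathrm d\lambda_i=\mu_i\upsilon$ for a closed $1$-form $\upsilon=\sum p_i\omega^i$, and $\mathrm df=-3\mu_1\mu_2\mu_3\,\upsilon$. The Codazzi equations give
$$\omega_{12}=\frac{\mu_1p_2\,\omega^1+\mu_2p_1\,\omega^2+t\,\omega^3}{\mu_3},$$
and therefore
$$[e_1,e_2]=-\frac{\mu_1p_2\,e_1+\mu_2p_1\,e_2}{\mu_3}-\frac{\mu_3t}{\mu_1\mu_2}\,e_3. \tag{2.3}$$
Evaluating the Gauss equation $\mathrm d\omega_{12}=\omega_{31}\wedge\omega_{23}-K_{12}\,\omega^1\wedge\omega^2$ on $(e_1,e_2)$ and on $(e_3,e_1)$ yields
$$\mu_1e_2p_2-\mu_2e_1p_1=\mu_3\Big(K_{12}-p_3^2+\frac{2t^2}{\mu_1\mu_2}\Big)+\frac{(6+\mu_2^2)p_1^2+(6+\mu_1^2)p_2^2}{\mu_3},\tag{2.4}$$
$$e_1t=\mu_1e_3p_2+\Big(a_1+\frac{\mu_1}{\mu_3}\Big)tp_1-(\mu_3+\mu_1a_1)p_2p_3,\tag{2.5}$$
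where $a_1=(\mu_3-\mu_2)(\mu_2\mu_3-2\mu_1^2)/(\mu_1\mu_2\mu_3)$. Finally, (2.2) becomes
$$\sum_i(9-\mu_i^2)p_i^2+3t^2=\tfrac12\Sigma. \tag{2.6}$$

### 2.2. The space of integral elements

The first step iterates the computations of Simons and of Peng and Terng [11].

**Proposition 2.1.** *The image of $Z$ under any finite list of invariants is compact.*

*Proof.* By (2.1) and the Gauss and Ricci identities, $\Delta\nabla^jh$ is a polynomial in $h,\dots,\nabla^jh$. We claim that
$$|\nabla^mh|^2=P_m(h,\dots,\nabla^{m-1}h) \tag{2.7}$$
for invariants $P_m$ that do not depend on the solution. For $m=1$ this is (2.2). If we apply $\Delta$ to (2.7), the only term involving $\nabla^{m+1}h$ is $2|\nabla^{m+1}h|^2$. The claim follows by induction.

Thus each $|\nabla^mh|$ is bounded on $Z$. In normal coordinates, the Taylor coefficients of $g$ and $h$ are universal polynomials in the tensors $\nabla^mh(0)$. Every sequence in $Z$ therefore has a subsequence that converges coefficientwise in normal coordinates. Its limit satisfies (1.1). ∎

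Let $F$ be the field of real Puiseux series in a positive infinitesimal $\epsilon$. A *formal curve* is an element $\xi\in\epsilon\,\mathbb R[[\epsilon]]^3$.

**Proposition 2.2.** *Let $I,J$ be invariants, and suppose that $I\le I_0\in\mathbb R$ on $Z\cap\{J=0\}$. If $\xi$ is a formal curve in a formal solution and $J\circ\xi=0$, then $I\circ\xi\le I_0$ in $F$. In particular, if also $I(0)=I_0$, then $\mathrm dI(\xi'(0))=0$.*

*Proof.* Let $\mathcal A\subset\mathbb R[[X]]$ be the algebra generated by $1/\det g$ and all partial derivatives, of order $\ge0$, of the entries of $g$ and $h$. Any $\mathbb R$-algebra homomorphism $\chi\colon\mathcal A\to\mathbb R$ gives a homomorphism of differential algebras
$$a\mapsto\sum_\nu\chi(\partial^\nu a)X^\nu/\nu!.$$
If $\chi(g)>0$, this produces a formal solution on which $I,J$ take the values $\chi(I),\chi(J)$.

To find such $\chi$ we use a standard argument of differential algebra [10, 14]. List the derivatives by order, then by entry, then lexicographically. Call a derivative $u$ *dependent* if it is algebraic over the field generated by its predecessors. Let $R_u(u)=0$ be a relation of least degree whose coefficients are polynomials in those predecessors. Then $R_u'(u)\ne0$. Differentiating the relation expresses $R_u'(u)\,\partial^\nu u$, for $\nu\neq0$, as a polynomial in the predecessors of $\partial^\nu u$.

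By Dickson's lemma, all dependent derivatives are derivatives of finitely many of them. Let $\Phi$ be the product of the corresponding $R_u'(u)$. Let $\mathcal B$ be generated by $1/\Phi$, $1/\det g$ and the derivatives up to a sufficiently high order. Then $I,J\in\mathcal B$, and $\mathcal A[1/\Phi]$ is a polynomial ring over $\mathcal B$ in the remaining independent derivatives. So every homomorphism $\mathcal B\to\mathbb R$ extends to $\mathcal A[1/\Phi]$.

The real points of $\mathcal B$ with $g>0$ form a semialgebraic set. Let $\mathcal S\subset\mathbb R^2$ be the closure of its image under $(I,J)$. By Proposition 2.1, $\mathcal S\subset(I,J)(Z)$. Hence $J=0$ implies $I\le I_0$ on $\mathcal S$, and so also on its extension $\mathcal S(F)$.

If $\Phi\circ\xi\neq0$, restriction to $\xi$ is an $F$-point of $\mathcal B$ with $g>0$, so $(I\circ\xi,J\circ\xi)\in\mathcal S(F)$.

For arbitrary $\xi$ and each $N\ge1$, there is a $v\in\mathbb R^3$ with $\Phi(\xi+\epsilon^Nv)\ne0$. Otherwise, differentiation in $v$ would show that every derivative of $\Phi$ vanishes at the origin. Since $\mathcal S(F)$ is closed in the order topology, letting $N\to\infty$ again gives $(I\circ\xi,J\circ\xi)\in\mathcal S(F)$. The last assertion follows by using both $\xi(\epsilon)$ and $\xi(-\epsilon)$. ∎

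### 2.3. The tableau

**Lemma 2.3.** *Let $m\ge2$, and let $\iota$ be a half-turn preserving $h,\dots,\nabla^{m-1}h$ at the origin of a formal solution. Then $\Psi=\nabla^mh(0)-\iota^*\nabla^mh(0)$ is totally symmetric, trace-free and odd under $\iota$. With summation over repeated indices, it satisfies*
$$\phi_{ij}\Psi_{ij\dots}=0,\qquad T_{ijk}\Psi_{ijk\dots}=0. \tag{2.8}$$
*If $m\ge3$, it also satisfies*
$$h_{ijkl}\Psi_{ijkl\dots}=0,\qquad 2\phi_{kl}h_{ijnk}\Psi_{ijnl\dots}=3\,T_{ijn}T_{kln}\Psi_{ijkl\dots}. \tag{2.9}$$

*Proof.* Permuting indices changes $\nabla^mh$ by a polynomial in lower derivatives, which cancels in $\Psi$. The trace vanishes because $H$ is constant. In the same way, (2.8) follows from the $m$-th derivative of $|\phi|^2=2$ and the $(m-1)$-st derivative of (2.2).

Next, contract the Hessian of (2.2) with $\phi$. The only term of third order in $h$ is a multiple of $T_{ijn}\phi_{kl}h_{ijnkl}$. Modulo polynomials in $h$ and $T$, this equals $T_{ijn}\phi_{kl}h_{klijn}$. By the third derivative of $|\phi|^2=2$, the latter is $-3T_{ijn}T_{kln}h_{klij}$. Hence
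$$\phi_{kl}h_{ijnk}h_{ijnl}-3T_{ijn}T_{kln}h_{klij}+\tfrac92H\phi_{kl}(\phi^2)_{ij}h_{ijkl}$$
is a polynomial in $h$ and $T$. Differentiate this identity, and the identity $|\nabla^2h|^2=P_2(h,T)$, $m-2$ times. Together with (2.8), this gives (2.9). ∎

If $\iota$ preserves $h$ and $T$, and these equations force $\Psi=0$ for every $m$, then $\iota$ preserves the whole formal solution in normal coordinates.

### 2.4. Extremal integral elements

**Proposition 2.4.** *Suppose that $f$ is not constant on $Z$ and that $\Sigma$ does not vanish identically on $Z$. Then some formal solution has an axis.*

*Proof.* Call a value of $f$ *exceptional* if the corresponding $\lambda_i$ are distinct and satisfy
$$K_{23}+K_{31}+K_{12}=\lambda_1K_{23}+\lambda_2K_{31}+\lambda_3K_{12}=0. \tag{2.10}$$
The $\lambda_i$ are then the roots of $\lambda^3-3H\lambda^2-3c\lambda+cH$, so there is at most one exceptional value.

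If there is one, then $c+H^2=\frac13$. Moreover $c>0$, because the discriminant of the cubic is $108c(c+H^2)^2$. Since $|f|\le2/\sqrt3$, it follows that $\Sigma=2-3Hf>0$ on all of $Z$.

In every case $\Sigma$ is affine in $f$ and nonnegative on $Z$. Thus one of the two extreme values of $f$ on $Z$, say $f_0$, is not exceptional and has $\Sigma>0$. By Proposition 2.2, with $I=\pm f$ and $J=0$, every formal solution with $f(0)=f_0$ has $\mathrm df=\mathrm d\Sigma=0$ at the origin.

*Case 1: the principal curvatures at $f_0$ are distinct.* Take any such solution. Then $p_i(0)=0$, so the cubic form of $T(0)$ is $6tX^1X^2X^3$ with $t\neq0$. The half-turns about all three principal axes preserve $h$ and $T$ at the origin.

Apply Lemma 2.3 to one of these half-turns. The trace condition and (2.8) say that $\Psi_{ii\dots}/\mu_i$ is independent of $i$ and that $\Psi_{123\dots}=0$. By exchanging pairs of equal indices, every component can be made to contain $123$, except when $m=2$ and each index occurs an even number of times. Those remaining components vanish because $\Psi$ is odd. So the solution is invariant under all three half-turns.

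If $f$ were constant along all three axes, then $e_ip_i(0)=0$ for each $i$. By (2.4), $(K_{23},K_{31},K_{12})$ would be proportional to $(\mu_1,\mu_2,\mu_3)$. This implies (2.10), contrary to the choice of $f_0$. Hence the solution has an axis.

*Case 2: two principal curvatures at $f_0$ coincide.* Put $N_{kl}=T_{ijk}T_{ijl}$. Among the formal solutions with $f(0)=f_0$, choose one that maximizes $I=\phi_{kl}N_{kl}$.

At the origin, write $\phi=\rho(e_3\otimes e_3-\frac13g)$ with $\rho\ne0$. Differentiating $|\phi|^2=2$ gives
$$T_{33k}=0,\qquad \rho\,h_{33kl}=-N_{kl}.$$
With $w=X^1+\mathrm iX^2$, the cubic form of $T$ is therefore
$$\operatorname{Re}(\alpha w^3)+3X^3\operatorname{Re}(\beta w^2),\qquad(\alpha,\beta)\ne(0,0).$$
After a rotation, we may assume that $\alpha\ge0$.

For any half-turn as in Lemma 2.3, the polynomial $\Psi$ is annihilated by $\partial_3^2$ and by $\partial_w\partial_{\bar w}$. Hence
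$$\Psi=\operatorname{Re}\big(\psi w^{m+2}+\psi'X^3w^{m+1}\big)$$
for some $\psi,\psi'\in\mathbb C$. The second equation of (2.8) reads
$$\operatorname{Re}\Big[\big(4(m+2)\alpha\psi+6\bar\beta\psi'\big)w^{m-1}+4(m-1)\alpha\psi'X^3w^{m-2}\Big]=0. \tag{2.11}$$

*Suppose first that $\alpha=0$.* Take $\iota(w,X^3)=(-w,X^3)$. Equation (2.11) gives $\psi'=0$. For $m=2$, oddness then gives $\psi=0$.

For $m\ge3$, the tensor $\Psi$ has components only in the $w$-plane, on which $\phi$ is scalar. So (2.9) gives $T_{ij3}T_{kl3}\Psi_{ijkl\dots}=0$, that is, $\bar\beta^2\psi=0$. The solution is therefore $\iota$-invariant. Since $\beta\ne0$, the double eigenvalue splits to first order along the $X^3$-axis, so $f$ is not constant there.

*Now suppose that $\alpha>0$.* On the plane orthogonal to the simple eigenvector, the trace-free part of $h$ has differential $\alpha\,\mathrm dw+\beta\,\mathrm dX^3$. Its zero set is thus a formal curve on which $f=f_0$, with tangent vector $Y=(v,1)$, where $v=-\beta/\alpha$. Proposition 2.2, with $J=f-f_0$, gives $\mathrm dI(Y)=0$.

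We compute this derivative, letting $a,b,d$ range over $1,2$. The matrix $(N_{ab})$ is scalar, so $(h_{ab33})$ is scalar by the Ricci identity. The symmetric tensor $h_{abd3}=h_{ab3d}$ has trace $N_{d3}/\rho$. Write its trace-free part as $\operatorname{Re}(\zeta w^3)$. Then
$$0=\tfrac12\mathrm d\Sigma(e_3)=T_{ijk}h_{ijk3}=4\alpha\operatorname{Re}\zeta .$$
Using $N_{a3}X^a=2\alpha\operatorname{Re}(\bar\beta w)$, we find
$$
\begin{aligned}
\tfrac12\mathrm dI(Y)&=N_{a3}T_{a3b}Y^b+\rho\,T_{ab3}h_{ab3d}Y^d\\
&=\tfrac32N_{a3}T_{a3b}Y^b+2\rho\operatorname{Re}(\bar\beta\zeta v)=-3\operatorname{Re}\beta^3 .
\end{aligned}
$$
Thus $\beta^3$ is imaginary. A further rotation through a multiple of $2\pi/3$ makes $\beta$ imaginary, and then $\iota(w,X^3)=(\bar w,-X^3)$ preserves $h$ and $T$.

For $m\ge3$, (2.11) gives $\psi'=\psi=0$. For $m=2$ it gives $\operatorname{Re}\psi'=0$, while oddness says that $\psi'$ is real. So again $\psi'=\psi=0$, and the solution is $\iota$-invariant. Since $\alpha\neq0$, the double eigenvalue splits to first order along the $X^1$-axis. ∎

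## 3. Solutions with an axis

Throughout this section we suppose, for a contradiction, that some formal solution has an axis.

### 3.1. The equations along the axis

Take the axis to be the $X^3$-axis, put $\epsilon=X^3$, and work over $F[[X^1,X^2]]$. Since $f$ is not constant on the axis, the principal curvatures there are distinct elements of $F$. By Hensel's lemma there is a principal frame, to which Section 2.1 applies.

The axis is a principal direction, which we label $e_3$. The half-turn preserves $e_3$ and reverses $e_1,e_2$. Hence $p_1$, $p_2$, and the derivatives $e_ap_3$, $e_at$ for $a=1,2$, all vanish on the axis.

On the axis, put $p=p_3\neq0$ and let a dot denote the derivation $p^{-1}e_3$. Define
$$\gamma=\mu_3,\quad x=\frac{\mu_1}{\gamma},\quad y=\frac{\mu_2}{\gamma},\quad k=x-y,\quad z=\gamma^{-2},\quad b=\frac{6z}{xy}.$$
Then
$$
\begin{gathered}
x=\tfrac{k-1}2,\quad y=-\tfrac{k+1}2,\quad xy=1-3z,\quad k^2=12z-3,\quad \dot\gamma=k\gamma,\quad\dot k=-12z,\\
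\lambda_1=H+\tfrac{k+3}6\gamma,\qquad\lambda_2=H+\tfrac{k-3}6\gamma,\qquad\lambda_3=H-\tfrac k3\gamma,\\
a_1=k-b,\qquad a_3=k(1+b),\qquad \Sigma=4-6(c+H^2)-Hk\gamma^3(1-z).
\end{gathered}
$$
In particular, $\gamma$ is not constant. Our unknown will be
$$q=-zp^2 .$$
Put $\tau=t/\gamma$, $E=\tau^2/p^2$, $\sigma=\dot p/p$ and $\theta=\dot\tau/\tau$. By (2.6),
$$E=\frac13-3z-\frac{z^2\Sigma}{6q},\qquad\sigma=k+\frac{\dot q}{2q},\qquad\theta=\sigma+\frac{\dot E}{2E}. \tag{3.1}$$
If $t$ vanishes on the axis, we set $\theta=0$ instead.

Equations (2.3)–(2.5) and $\mathrm d\upsilon=0$ give, on the axis,
$$e_1p_1=p^2A,\qquad e_2p_1=\tau pB,\qquad e_1p_2=\tau pC,\qquad e_2p_2=p^2D,$$
where
$$
\begin{aligned}
A&=x\sigma-\frac{yzK_{31}}q+\frac{2Ey}x+\frac{6z+x^2}y,& B&=\theta-kb-\frac1y,\\
D&=y\sigma+\frac{xzK_{23}}q-\frac{2Ex}y-\frac{6z+y^2}x,& C&=\theta-kb+\frac1x.
\end{aligned}\tag{3.2}
$$

Now apply $e_ne_1$ to (2.6), for $n=1,2$, and restrict to the axis. Use the derivative of (2.6) along the axis to eliminate $\dot\Sigma$. This gives
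$$\sum_{a=1}^2(9-\mu_a^2)(e_1p_a)(e_np_a)+(9-\gamma^2)p\,(e_ne_1p_3-\dot p\,e_np_1)+3t\,(e_ne_1t-\dot t\,e_np_1)=0. \tag{3.3}$$
The second derivatives are computed from (2.5) and from the identity
$$e_1p_3=e_3p_1-p_1p_3+\frac{\mu_2t}{\mu_1\mu_3}\,p_2,$$
both of which hold off the axis as well. To commute $e_n$ with $e_3$ on the axis, we use
$$[e_1,e_3]=\tfrac xy\,p\,e_1+\tfrac yx\,\tau e_2,\qquad[e_2,e_3]=-\tfrac xy\,\tau e_1-\tfrac yx\,p\,e_2.$$
For $n=1$, dividing (3.3) by $-\gamma^2p^4$ gives
$$\mathcal F:=(x^2-9z)A^2+(y^2-9z)EC^2+(1-9z)U-3EV=0, \tag{3.4}$$
where
$$
\begin{aligned}
U&=\dot A+\big(\sigma+\tfrac xy-1\big)A+\tfrac yxE(B+C),\\
V&=x\big[\dot C+(\sigma+\theta-k+\tfrac32b)C\big]+yD+(x-b-\theta)A.
\end{aligned}
$$
For $n=2$ and $t\ne0$, we need only the form of the result. After division by $-\gamma^2\tau p^3$ it is
$$(1-9z)\dot B-3x\dot D=\mathcal Q, \tag{3.5}$$
where $\mathcal Q$ has degree at most two in $\sigma,\theta,A,B,C,D$, with coefficients in $\mathbb R[E,x^{\pm1},y^{\pm1}]$.

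Since the dot acts as $k\gamma\,\mathrm d/\mathrm d\gamma$, equation (3.4) is an ordinary differential equation for $q(\gamma)$. Exchanging $e_1,e_2$ and reversing the sign of $h$ leaves $\gamma$ and $q$ unchanged and sends $(k,H)$ to $(-k,-H)$. Denote this substitution by a star, so that $A^*=-D$ and $C^*=-B$. Then $q$ satisfies both equations
$$\mathcal F=\mathcal F^*=0. \tag{3.6}$$

### 3.2. The leading term

These are identities in a differential field, so we may examine them at $\gamma=\infty$, far from the real range of $\gamma$. Embed $L=\mathbb C(\gamma,k)$ in $\mathbb C((1/\gamma))$. At the resulting place, $k^2\to-3$, and $x,y$ tend to the two primitive cube roots of unity. Put
$$s=\sigma/k,\qquad j=1/(3q).$$
In the limit, with $s$ and $j$ held fixed, (3.1) and (3.2) become $E=\frac13$, $\theta=\sigma$ and
$$A=x(\sigma+\tfrac23)+1+j,\quad B=\sigma-x,\quad C=\sigma+y,\quad D=y(\sigma-\tfrac23)-1-j.$$
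Substitute these in (3.4), using $\dot j=2(k-\sigma)j$. The terms in $\dot\sigma$ cancel, and $\mathcal F$ and $\mathcal F^*$ become $xG_0+yG_1$ and $yG_0+xG_1$, where
$$G_0=-4(s-\tfrac13)(s-\tfrac23)+j(2s+\tfrac23),\qquad G_1=j(j-2s+\tfrac53). \tag{3.7}$$
The common zeros of $G_0$ and $G_1$ are
$$(s,j)=(\tfrac13,0),\quad(\tfrac23,0),\quad(1,\tfrac13). \tag{3.8}$$

**Lemma 3.1.** *The element $q$ is algebraic over $L$, and its Puiseux expansion at $\gamma=\infty$ has the form $q=1+o(1)$.*

*Proof.* Suppose that $q$ is transcendental over $L$. Then $t\ne0$, by (3.1). Extend the place to $L(q)$ so that $q\to2$, and then to $L(q,\dot q,\ddot q)$. Write $O(u)$ for a multiple of $u$ by an element that is finite at this place, and $o(u)$ for a multiple by an element that vanishes there. Let $\nu=1$ if $\sigma$ is finite, and $\nu=\sigma$ otherwise.

The elements $z$ and $z^2\Sigma$ are $o(1)$, and so are their derivatives. Hence (3.1) gives
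$$E=\tfrac13+o(1),\qquad\theta=\sigma+o(\nu),\qquad\dot\theta=(1+o(1))\dot\sigma+o(\nu^2).$$
Equation (3.5) becomes $(-2+o(1))\dot\sigma=O(\nu^2)$, so $\dot\sigma=O(\nu^2)$. The terms discarded in deriving (3.7) are therefore $o(\nu^2)$, and (3.6) gives $G_0,G_1=o(\nu^2)$.

The term $-4s^2$ in $G_0$ now forces $\sigma$ to be finite. We obtain a common zero of $G_0$ and $G_1$ with $j=\frac16$, contradicting (3.8).

So $q$ is algebraic over $L$ and has a Puiseux expansion in $1/\gamma$. The expansion respects the derivation, because derivations extend uniquely to algebraic extensions. Every such series $u$ satisfies $\dot u=O(u)$, so $\sigma,\theta,B,C$ are finite.

If $q\to0$, which includes the case $t=0$, then $A\sim j$, $E=o(j)$ and $U,V=O(j)$. Thus $\mathcal F\sim x^2j^2\neq0$, which is impossible.

Hence $j$ is finite, and $(s,j)$ tends to one of the points (3.8). If $q\to\infty$, then $s=1+\frac\gamma{2q}\frac{\mathrm dq}{\mathrm d\gamma}$ has a limit greater than $1$, which (3.8) excludes. Therefore $j\to\frac13$, that is, $q\to1$. ∎

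### 3.3. The higher terms

Consider a Puiseux series $\tilde q=1+o(1)$, and alter it by a series $\delta$ of exact order $\gamma^{-r}$, with $r>0$. To leading order, $s$ changes by $-r\delta/2$ and $j$ by $-\delta/3$. By (3.7), $\mathcal F$ and $\mathcal F^*$ change by $\ell_r\delta+o(\delta)$ and $\ell_r^*\delta+o(\delta)$, where
$$\ell_r=\big(\tfrac12-r\big)+k\big(\tfrac23r-\tfrac7{18}\big).$$
The two coefficients of $\ell_r$ never vanish together.

This gives a test. Suppose that, at a trial series $\tilde q$,
$$\mathcal F=(u_0+ku_1)\gamma^{-r}+o(\gamma^{-r}),\qquad\mathcal F^*=(u_0-ku_1)\gamma^{-r}+o(\gamma^{-r}),$$
with $u_0,u_1\in\mathbb C$. Since $q$ satisfies (3.6), we must have $q-\tilde q=O(\gamma^{-r})$, and
$$(u_0,u_1)\ \text{ is a multiple of }\ \big(\tfrac12-r,\ \tfrac23r-\tfrac7{18}\big). \tag{3.9}$$

**Proposition 3.2.** *No formal solution has an axis.*

*Proof.* First take $\tilde q=1$ and put $\eta=H/(k\gamma)=\eta^*$. Modulo $O(z)$, the formulas of Section 3.1 give
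$$
\begin{gathered}
E=\tfrac13-\tfrac12\eta,\qquad\theta=k(1+\tfrac34\eta),\qquad A=-\tfrac12-\tfrac k6,\qquad C=x+\tfrac34k\eta,\\
U=\tfrac12-\tfrac k6,\qquad V=1-\tfrac k3+\tfrac34\eta,\qquad\mathcal F=(1-\tfrac34k)\eta.
\end{gathered}
$$
The vector $(1,-\frac34)$ is not a multiple of $(-\frac12,\frac5{18})$. So (3.9), with $r=1$, forces $H=0$.

Next take $\tilde q=1-z$. We first compute with $c=-4$, so that $\Sigma=28$. Modulo $O(z^3)$,
$$
\begin{aligned}
\sigma&=k(1+z+z^2),\\
\theta&=k(1+10z+110z^2),\\
3E&=1-9z-14z^2,\\
A&=-\tfrac12+z-\tfrac{40}3z^2-k\big(\tfrac16+\tfrac13z\big),\\
C&=-\tfrac12(1+3z+9z^2)+\tfrac k2(1+5z+175z^2),\\
U&=\tfrac12(1-z-61z^2)-\tfrac k6(1-z-161z^2),\\
V&=1+2z-260z^2-\tfrac k3(1+2z-960z^2),\\
(x^2-9z)A^2&=\tfrac16-\tfrac32z+4z^2-k\big(\tfrac16+\tfrac12z+\tfrac{86}9z^2\big),\\
(y^2-9z)C^2&=1+\tfrac{15}2z+\tfrac{531}2z^2+\tfrac k2(7z-97z^2).
\end{aligned}
$$
Here we used $k^2=12z-3$, $\dot z=-2kz$, $\dot k=-12z$, $D=-A^*$ and $B=-C^*$. Substitution in (3.4) yields
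$$\mathcal F=\Big(\frac{994}3-\frac{3074}9k\Big)z^2+O(z^3). \tag{3.10}$$

For general $c$, the only changes to $E,A,B,C,D$ modulo $O(z^2)$ are that $A$ gains $-(c+4)yz$ and $D$ gains $(c+4)xz$. Hence
$$\mathcal F=-(c+4)\big(1+\tfrac23k\big)z+O(z^2).$$
The vector $(1,\frac23)$ is not a multiple of $(-\frac32,\frac{17}{18})$. So (3.9), with $r=2$, forces $c=-4$.

Now (3.10) applies. But $(\frac{994}3,-\frac{3074}9)$ is not a multiple of $(-\frac72,\frac{41}{18})$. This contradicts (3.9) with $r=4$. ∎

## 4. Rigidity

The main result follows by combining the last two sections.

**Theorem 4.1.** *Let $M^3$ be a connected smooth hypersurface, not necessarily complete, in a Riemannian $4$-manifold of constant curvature. If $M$ has constant mean curvature and constant scalar curvature, then its principal curvatures are constant.*

*Proof.* We may assume that $\phi\neq0$ and normalize as in Section 1.3. The Taylor series of $(g,h)$ at each point of $M$ is a formal solution. Suppose that the principal curvatures are not constant. Then $f$ takes more than one value on $Z$, and $\Sigma=|\nabla h|^2$ is positive somewhere on $Z$. Proposition 2.4 gives a formal solution with an axis, contrary to Proposition 3.2. ∎

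Hypersurfaces with constant principal curvatures in these spaces are classically known [5]. Locally, each is of one of three kinds:

- totally umbilic;
- a standard product, whose two principal curvatures have product $-c$;
- a tube about the Veronese surface in a sphere.

Selecting the minimal ones gives Bryant's conjecture, together with its Euclidean and hyperbolic counterparts.

**Corollary 4.2.** *A connected minimal hypersurface of the unit sphere $S^4$ with constant scalar curvature is an open part of an equator, of the Clifford hypersurface $S^1(\sqrt{1/3})\times S^2(\sqrt{2/3})$, or of Cartan's minimal hypersurface. In particular, $|h|^2\in\{0,3,6\}$. A minimal hypersurface of $\mathbb R^4$ or $\mathbb H^4$ with constant scalar curvature is totally geodesic.*
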